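\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cl}{\text{ closed}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dist}{dist}
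\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]

\title{Ising and Potts models along a curved boundary:\\ Airy asymptotics for correlations and interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $x,y$ be boundary points of a smooth domain $\Omega\subset\R^d$, $d\ge2$. Suppose that the shortest path from $x$ to $y$ is non-degenerate and runs along a curved part of the boundary, as happens outside a convex obstacle. We consider the random-cluster model in $n\Omega\cap\Z^d$ with free boundary condition, for any $q\ge1$ and any $p<p_c$. We first prove that the two-point function between $nx$ and $ny$ equals $\exp(-nL-n^{1/3}\cA+O(\log n))$. Here $L$ is the length of the path, measured with the inverse correlation length, and $\cA$ is an explicit curvature integral proportional to the first zero of the Airy function. This covers the spin correlations of the Ising and Potts models at all temperatures above critical. We then prove that the distance from the connecting cluster to the boundary, rescaled by $n^{2/3}$ along the path and by $n^{1/3}$ across it, converges to a Ferrari--Spohn diffusion.

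By duality, both results apply to the interface of the planar Ising and Potts models at all temperatures below critical. This settles the two problems on spin systems proposed by Ott and Velenik.
\end{abstract}

\section{Introduction and main results}

Above the critical temperature, the correlation between two distant spins of an Ising or Potts model follows the Ornstein--Zernike law $|z|^{-(d-1)/2}e^{-\tau(z)}$, where $\tau$ is a norm~\cite{CIV03,CIV08}. The correlation is carried by a long thin cluster, which behaves like a directed random walk. In the plane, the same cluster describes a low-temperature interface. Inside a macroscopic domain, the exponential rate is given by a shortest-path problem for $\tau$; see~\cite{PV99} for the planar Ising model. If the shortest path runs along a flat wall, the interface converges to a Brownian excursion~\cite{IOVW20}.

This paper treats the case in which the shortest path is pressed against a \emph{curved} part of the boundary. For linear equations and for Markov processes, curvature is known to produce a correction of order $n^{1/3}$ in the exponent:
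\begin{itemize}
\item In the shadow of a convex obstacle, high-frequency fields are carried by creeping waves, whose attenuation is governed by the zeros of the Airy function~\cite{LK59,LBL67}. Short-time heat kernels have a similar expansion~\cite{IK88,Hsu89}.
\item A Brownian bridge kept above a semicircle or a parabola converges locally to what is now called the Ferrari--Spohn diffusion~\cite{FS05}. Lattice paths avoiding a disc are discussed in~\cite{NPSVV19}.
\item The closest work is that of Ott and Velenik~\cite{OV25}, on a one-dimensional random walk above a concave floor. They show that the correction to the large deviation probability is $e^{-\Theta(n^{1/3})}$, and they find the height exponent $1/3$, the correlation exponent $2/3$ and the tail exponent $3/2$.
\end{itemize}
Ferrari--Spohn limits are also known when a flat wall competes with a penalty on the enclosed area:
\begin{itemize}
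\item for random walks~\cite{ISV15};
\item for the planar Ising interface in a vanishing magnetic field~\cite{IOSV22}, and for level lines of the low-temperature discrete Gaussian surface (see~\cite{CL26} and the references there).
\end{itemize}

Ott and Velenik name two problems as the intended applications of their work. One is the planar Ising interface along a concave piece of boundary. The other is the Ising two-point function between two points of such a piece, in any dimension $d\ge2$. We solve both, for all random-cluster models with $q\ge1$ and up to the critical point. We obtain the exact constant in front of $n^{1/3}$, with a logarithmic error, together with the scaling limit. To our knowledge, even the order of the correction had not been established for these models.

Three difficulties are absent from the random walk problem. The boundary attracts the cluster. The Ornstein--Zernike representation is only valid in a cone of directions, while our path may turn by any angle. Finally, for $d\ge3$, the cluster can slide sideways along the obstacle. Our main tool is an explicit pair of super- and subharmonic functions for the effective walk. Their form is borrowed from the creeping wave ansatz of~\cite{LK59,LBL67}. They are accurate up to a polynomial factor, which is also the price of gluing different directions, and they leave room for a boundary layer of logarithmic width. The attraction of the boundary is then bypassed by monotonicity, an idea taken from~\cite{IOVW20}. The resulting estimate is precise enough to cut out a window of length $n^{2/3}\log^4n$, inside which the cluster can be compared directly with a Brownian bridge.

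\subsection{Notations and main objects}

Fix $d\ge2$, $q\ge1$ and $0<p<p_c(d,q)$. For a subgraph $G$ of $\Z^d$, let $\phi_G$ be the random-cluster measure on $G$ with free boundary condition (the increasing limit, if $G$ is infinite), and let $\phi=\phi_{\Z^d}$. The cluster of a vertex $a$ is $\cC_a$. We use the FKG inequality, finite energy, the domain Markov property and the comparison of boundary conditions without further comment~\cite{Gri06}. The positive constants $c,C$ may change from line to line and do not depend on $n$, which is always large.

By~\cite{DRT19}, the wired measure on a box satisfies
\begin{equation}\label{eq:decay}
\phi^{\mathrm{wired}}_{[-r,r]^d}\bigl(0\lra\partial[-r,r]^d\bigr)\le Ce^{-cr}.
\end{equation}
Hence~\cite[Theorems A and B]{CIV08} apply. There is a norm $\tau$ on $\R^d$ such that
\begin{equation}\label{eq:OZ}
\phi(0\lra z)\le e^{-\tau(z)},\qquad \phi(0\lra z)\asymp(1+|z|)^{-(d-1)/2}e^{-\tau(z)} .
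\end{equation}
Moreover, if $H$ is the dual norm, the Wulff shape $\bK=\{H\le1\}$ has an analytic boundary with positive curvature. Thus $\tau$ and $H$ are smooth away from $0$, the maps $\nabla\tau$ and $\nabla H$ are inverse bijections between $\{\tau=1\}$ and $\partial\bK$, and the Hessian $\nabla^2H(t)$ is non-negative with kernel $\R t$.

Let $\Omega\subset\R^d$ be a connected open set with compact $C^\infty$ boundary. Let $\rho$ be the signed Euclidean distance to $\partial\Omega$, positive in $\Omega$, and let $\nu=\nabla\rho$. We denote by $\Lambda_n$ the graph induced by $n\bar\Omega\cap\Z^d$ and call $h(z)=n\rho(z/n)$ the \emph{height} of $z$. Fix distinct $x,y\in\partial\Omega$, and vertices $x_n,y_n\in\Lambda_n$ at bounded distance from $nx,ny$. Throughout, we assume the following.
\begin{itemize}
\item[(H1)] There is a unique path of minimal $\tau$-length from $x$ to $y$ in $\bar\Omega$, and it lies in $\partial\Omega$. We call it $\gamma:[0,L]\to\partial\Omega$, with $\tau(\dot\gamma)=1$.
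\item[(H2)] The curvature $\kappa=\nabla^2\rho(\gamma)[\dot\gamma,\dot\gamma]$ is positive on $[0,L]$.
\item[(H3)] The point $y$ is not conjugate to $x$ along $\gamma$, for the Finsler metric that $\tau$ induces on $\partial\Omega$. This condition is empty when $d=2$.
\end{itemize}
The main example is the exterior of a smooth convex body with positive curvature. There, every shortest path between boundary points lies in $\partial\Omega$, since a chord would enter the body. So (H1)--(H3) hold for every $y\ne x$ outside the cut locus of $x$, which is a closed set of measure zero, and a single point when $d=2$.

Let $-\omega_1\approx-2.338$ be the largest zero of $\Ai$, and $\psi(r)=\Ai(r-\omega_1)$. Along $\gamma$, set
\begin{equation}\label{eq:param}
\bt=\nabla\tau(\dot\gamma),\qquad \sigma^2=\nabla^2H(\bt)[\nu,\nu],\qquad \lambda=\bigl(2\kappa/\sigma^4\bigr)^{1/3}.
\end{equation}
We have $\sigma^2>0$, because $\bt\cdot\dot\gamma=1$ and $\nu\cdot\dot\gamma=0$.

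\subsection{Results}

\subsubsection{The two-point function}

\begin{theorem}\label{thm:free}
As $n\to\infty$,
\[
\log\phi_{\Lambda_n}(x_n\lra y_n)=-nL-n^{1/3}\cA+O(\log n),
\qquad
\cA=\omega_1\int_0^L\Bigl(\frac{\kappa(s)^2}{2\sigma(s)^2}\Bigr)^{1/3}ds .
\]
\end{theorem}
\begin{proof}
The exponent is identified in~\eqref{eq:total}. The lower bound is Lemma~\ref{lem:LB} and the upper bound is Lemma~\ref{lem:UB}.
\end{proof}

For $q=2$ and $p=1-e^{-2\beta}$, the probability $\phi_{\Lambda_n}(x_n\lra y_n)$ is the spin--spin correlation of the Ising model on $\Lambda_n$ with free boundary condition, at any $\beta<\beta_c$. For integer $q\ge3$, it is the normalized Potts two-point function.

\subsubsection{Scaling limit of the cluster}

Let $\cC_n$ be the cluster of $x_n$ under $\phi_{\Lambda_n}(\,\cdot\mid x_n\lra y_n)$. Fix $s_*\in(0,L)$, put $z_*=n\gamma(s_*)$ and $t_*=\bt(s_*)$, and measure time near $z_*$ by
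\[
\fs(z)=n^{-2/3}\,t_*\cdot(z-z_*).
\]
Let $(\cX(s))_{s\in\R}$ be the stationary Ferrari--Spohn diffusion on $(0,\infty)$ with generator
\[
\frac{\sigma^2}{2}\frac{d^2}{dr^2}+\sigma^2\lambda\,\frac{\psi'(\lambda r)}{\psi(\lambda r)}\frac{d}{dr},
\qquad \sigma=\sigma(s_*),\quad\lambda=\lambda(s_*).
\]
Its invariant density is proportional to $\psi(\lambda r)^2$.

\begin{theorem}\label{thm:FS}
There are $\delta>0$ and couplings of $\cC_n$ with $\cX$ such that, for every $r>0$,
\[
\max\Bigl\{\bigl|n^{-1/3}h(z)-\cX(\fs(z))\bigr| \,:\, z\in\cC_n,\ |z-z_*|\le\delta n,\ |\fs(z)|\le r\Bigr\}\longrightarrow0
\]
in probability.
\end{theorem}
\begin{proof}
In Section~\ref{sec:FS}, Lemma~\ref{lem:window} reduces the claim to a mesoscopic window, and Lemma~\ref{lem:local} treats that window.
\end{proof}

\begin{remark}
With high probability, every open path from $x_n$ to $y_n$ passes within $o(n)$ of $z_*$ (Lemma~\ref{lem:loc}). So the times $\fs(z)$ above become dense in $[-r,r]$. The three exponents found in~\cite{OV25} all appear in the limit; in particular, $\log P(\cX(0)>r)\sim-\frac43(\lambda r)^{3/2}$.
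\end{remark}

\subsubsection{Planar interfaces}

Let $d=2$, let $\Omega$ be bounded and simply connected, and take $x_n,y_n$ on the outer face of $\Lambda_n$. Two curves from $x_n$ and $y_n$ to infinity split this face in two. Give the two halves the colours $i$ and $j$, and colour the bounded faces with $q\ge2$ colours, with a weight $e^{-\beta}$ for each edge of $\Lambda_n$ that separates different colours. This is the Potts model with Dobrushin boundary condition; let $\mathcal Z_n^{ij}$ be its partition function. For $(i,j)=(1,2)$, the \emph{interface} is the connected component of $x_n$ in the set of separating edges. It contains $y_n$.

\begin{corollary}\label{cor:potts}
Let $\beta>\beta_c=\log(1+\sqrt q)$, and let $\tau$ be the surface tension. Then
\[
\log\bigl(\mathcal Z_n^{12}/\mathcal Z_n^{11}\bigr)=-nL-n^{1/3}\cA+O(\log n),
\]
and Theorem~\ref{thm:FS} holds with the interface in place of $\cC_n$.
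\end{corollary}
\begin{proof}
Define $p$ by $p/(1-p)=q/(e^\beta-1)$. Then $p<p_c$ by~\cite{BD12}, and the surface tension is the norm in~\eqref{eq:OZ}. The Edwards--Sokal coupling and planar duality give $\mathcal Z_n^{12}/\mathcal Z_n^{11}=\phi_{\Lambda_n}(x_n\lra y_n)$ and realize the interface as a subset of $\cC_n$; see~\cite[Section~1]{IOVW20}.
\end{proof}

\begin{remark}
In the plane, let $dl$ and $k$ be the Euclidean length and curvature of $\gamma$. Let $\chi=\tau+\tau''$ be the stiffness in the tangent direction, with $\tau$ viewed as a function of the angle. Then $\sigma^2=1/(\tau\chi)$ and $\kappa=k/\tau^2$, so that
\[
\cA=\omega_1\int_\gamma\bigl(\chi k^2/2\bigr)^{1/3}dl,\qquad\lambda=(2\chi^2k)^{1/3}.
\]
\end{remark}

\subsection{Open problems}

\begin{itemize}
\item We do not determine the power of $n$ hidden in the error term. A formal computation suggests the prefactor $n^{-d/2}$.
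\item Our endpoints lie on the boundary. For interior points, the shortest path consists of segments and boundary arcs, and we expect each arc to contribute its own integral $\cA$.
\item We rely on the monotonicity of the free boundary condition. Stronger couplings along the boundary can pin the cluster, and the effect of curvature near the pinning transition is not addressed here.
\end{itemize}

\section{Reduction to a directed walk}

\subsection{Output of the section}

We need three tools: a renewal representation in the bulk, a comparison between $\phi_{\Lambda_n}$ and $\phi$, and a rough localization of the cluster.

A \emph{block} is a finite connected subgraph of $\Z^d$, taken up to translation, with two distinct marked vertices (its start and its end), possibly some labels, and a weight $\wt>0$. Its \emph{displacement} $\xi$ is the end minus the start. Blocks are concatenated by identifying the end of one with the start of the next. The identified vertices are called \emph{junctions}, and weights multiply.

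\begin{proposition}\label{prop:renewal}
For each $t_0\in\partial\bK$, there are a closed convex cone $\cY\subset\{z:t_0\cdot z\ge c|z|\}$, a constant $c_0>0$, a ball $U$ around $t_0$ of radius at most $c_0/2$, and four families of blocks (left, middle, right and exceptional) with the following properties.
\begin{enumerate}
\item[(i)] Left and middle blocks lie in $\mathrm{end}-\cY$. Right and middle blocks lie in $\mathrm{start}+\cY$.
\item[(ii)] Call \emph{string} either a single exceptional block, or a left block followed by $k\ge0$ middle blocks and a right block. For $a\ne b$ and $\Gamma\ni a,b$, the probability $\phi(\cC_a=\Gamma)$ is the total weight of the strings from $a$ to $b$ with union $\Gamma$.
\item[(iii)] The sum of $\wt\cdot\,e^{t_0\cdot\xi+c_0\diam}$ over all blocks is finite.
\item[(iv)] On $U$, the function $M(t)=\sum_{\mathrm{middle}}\wt\cdot\,e^{t\cdot\xi}$ equals $1+m(t)(H(t)-1)$, where $m$ is smooth and positive.
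\end{enumerate}
\end{proposition}

This is a version of the representations in~\cite{CIV08,OV18,AOV24}. We need it in every direction and for every $q$, so we derive it from~\cite{CIV08} in Appendix~\ref{app}. By (i), each junction $u$ is a \emph{cone point}: the cluster, as a union of closed edges, lies in $(u-\cY)\cup(u+\cY)$. In particular, $u$ lies on every path from $a$ to $b$ in the cluster. Also $k\le C|b-a|$.

Suppose that $t=\nabla\tau(b-a)\in U$, and multiply each weight by $e^{t\cdot\xi}$. The middle blocks then have a probability law $\mathsf p_t$, with exponential tails and mean displacement $m(t)\nabla H(t)$. By~\eqref{eq:OZ}, the strings from $a$ to $b$ have total tilted weight of order $|b-a|^{-(d-1)/2}$. The normalized law on these strings is the \emph{bridge}, and its union has the law of $\cC_a$ under $\phi(\,\cdot\mid a\lra b)$. Given $k$ and the two end blocks, the middle blocks are i.i.d.\ conditioned on their total displacement. Removing this conditioning and summing over $k$ costs at most a factor $|b-a|^C$. For the end blocks there is no such loss:
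\begin{equation}\label{eq:endtail}
P(\text{an end block has diameter}\ge r)\le Ce^{-cr},\qquad r\le|b-a|/4 .
\end{equation}
Indeed, attaching a fixed left and a fixed right block and using~\eqref{eq:OZ} shows that sequences of middle blocks with displacement $\xi$ have total tilted weight at most $C(1+|\xi|)^{-(d-1)/2}$. Together with (iii), this gives~\eqref{eq:endtail}.

\subsection{Comparison with the bulk}

Edges outside a graph are considered closed. We write $\bar\Gamma$ for the set of edges of $\Z^d$ that touch $\Gamma$. The next facts are standard; (c) is a form of ratio weak mixing~\cite{Ale98}.

\begin{lemma}\label{lem:comp}
Let $G'\subset G$ be subgraphs of $\Z^d$ and let $E$ be a finite set of edges.
\begin{enumerate}
\item[(a)] If $\Gamma\subset G$ is finite, connected and contains $a$, then $\phi_G(\cC_a=\Gamma)=\varpi(\Gamma)\,\phi_G(\bar\Gamma\cl)$, where $\varpi(\Gamma)=(\frac p{1-p})^{|E(\Gamma)|}q^{1-|V(\Gamma)|}$.
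\item[(b)] $\displaystyle 1\le\frac{\phi_{G'}(E\cl)}{\phi_G(E\cl)}\le\exp\Bigl(C\sum_{e\in E}e^{-c\dist(e,G\setminus G')}\Bigr)$.
\item[(c)] Let $|E|\le n^{2d}$. If $A$ is an increasing event depending on $E$, and $B$ depends on edges at distance at least $C\log n$ from $E$, then $\phi_G(A\cap B)\le2\phi(A)\phi_G(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), compare the weights of a configuration before and after closing the edges of $\Gamma$.

Conditioning an edge to be closed amounts to deleting it, so it suffices to prove (b) for one edge $e$. If $e\notin G'$, use finite energy. Otherwise, reveal under $\phi_G$ the clusters of the endpoints of the edges of $G\setminus G'$. If they miss $e$, what remains is a free measure on a subgraph of $G'$. Hence $0\le\phi_G(e\text{ open})-\phi_{G'}(e\text{ open})\le\phi(e\lra G\setminus G')$, and~\eqref{eq:decay} applies.

For (c), let $\phi^1$ be the wired measure on the $r$-neighbourhood of $E$, with $r$ a large multiple of $\log n$. Then $\phi_G(A\mid B)\le\phi^1(A)$. Let $S$ be the event that $E$ is not connected to the boundary of the neighbourhood. Applying~\eqref{eq:decay} in boxes halfway between the two gives $\phi^1(S\mid A)\ge\frac12$. Revealing the cluster of the boundary gives $\phi^1(A\cap S)\le\phi(A)$.
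\end{proof}

By (a), (b) and monotonicity,
\begin{equation}\label{eq:sandwich}
\phi(a\lra b,\ \cC_a\subset G)\le\phi_G(a\lra b)\le\phi(a\lra b\text{ in }G).
\end{equation}

\subsection{Localization}

For $\delta>0$, define the tube $\cT=\{z\in\Lambda_n:\dist(z,n\gamma)\le\delta n\}$.

\begin{lemma}\label{lem:loc}
For each $\delta>0$ there is $c>0$ with $\phi_{\Lambda_n}(x_n\lra y_n,\ \cC_{x_n}\not\subset\cT)\le e^{-n(L+c)}$.
\end{lemma}
\begin{proof}
Let $\sd$ be the intrinsic $\tau$-distance in $\bar\Omega$. On this event, the cluster contains a vertex $no$ with $\dist(o,\gamma)\in[\delta,2\delta]$, and there are $O(n^d)$ choices for it. By (H1) and compactness, $\sd(x,o)+\sd(o,y)\ge L+4c$. Define $r_x,r_y,r_o\ge0$ by
\[
r_x+r_y=L,\qquad r_x+r_o=\sd(x,o),\qquad r_y+r_o=\sd(y,o).
\]
The open $\sd$-balls with these radii around $x,y,o$ are disjoint, and $r_x+r_y+r_o\ge L+2c$.

Fill each ball with concentric annuli of width $\varepsilon$, leaving gaps of width $\varepsilon^2$. The rescaled cluster crosses all of them. A crossing joins two points at $\sd$-distance at least $\varepsilon-O(1/n)$. As $\partial\Omega$ is smooth, their $\tau$-distance is at least $(1-o_\varepsilon(1))\varepsilon$. By~\eqref{eq:OZ}, each crossing has probability at most $n^Ce^{-(1-o_\varepsilon(1))\varepsilon n}$. Lemma~\ref{lem:comp}(c) allows us to multiply these bounds, and it remains to take $\varepsilon$ small.
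\end{proof}

\section{Airy barriers for the effective walk}

\subsection{The phase}

Extend $\gamma$ slightly as a geodesic of $\partial\Omega$, and consider the unit-speed geodesics issued from a point just behind $x$. By (H3), they foliate a neighbourhood of $\gamma$ in $\partial\Omega$. This gives coordinates $(s,w)\in\R\times\R^{d-2}$ in which $\gamma(s)=(s,0)$ and the geodesics are the lines of constant $w$. Let $\bv$ be their velocity and $\bt=\nabla\tau(\bv)$. By the Gauss lemma, $ds$ is the restriction of $\bt$ to the tangent space; see~\cite[Chapters 6--8]{BCS00} for these facts. When $d=2$ there is no coordinate $w$, and all terms involving it should be dropped.

Define $\kappa,\sigma,\lambda$ on this neighbourhood as before, with $\bv$ in place of $\dot\gamma$, and put
\[
\Psi(s,w)=\int_0^s\tfrac12\omega_1\sigma^2\lambda^2(s',w)\,ds' .
\]
Note that $\Psi(y)=\cA$. Extend $s,\bv,\bt,\kappa,\sigma,\lambda,\Psi$ to be constant along the normals, and set $\Theta=s+\rho\,\bt\cdot\nu$. Extend $w$ affinely along the normals. Since $\sigma^2>0$, we can choose its normal derivative so that the last of the following identities holds on $\partial\Omega$:
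\begin{equation}\label{eq:geom}
\nabla\Theta=\bt,\quad \bv\cdot\nu=0,\quad \bv\cdot\nabla w_i=0,\quad \nabla^2H(\bt)[\nabla w_i,\nu]=0 .
\end{equation}
On $\partial\Omega$ we have $H(\nabla\Theta)=1$. The gradient of this function, which is $\nabla^2\Theta\,\bv$, is therefore a multiple $\mu\nu$ of the normal. Differentiating $\nabla H(\nabla\Theta)\cdot\nabla\rho=0$ along $\bv$ gives $\mu\sigma^2+\kappa=0$. Hence
\begin{equation}\label{eq:eikonal}
H(\nabla\Theta)=1-\kappa\sigma^{-2}\rho+O(\rho^2).
\end{equation}

On the lattice scale, define the phase and the reduced height
\[
\Phi(z)=n\Theta(z/n)+n^{1/3}\Psi(z/n),\qquad Z(z)=n^{-1/3}\lambda(z/n)h(z).
\]
Then
\begin{equation}\label{eq:total}
\Phi(y_n)-\Phi(x_n)=nL+n^{1/3}\cA+O(1).
\end{equation}
In the lower bound, we will steer the walk towards $y_n$ with a Gaussian factor $e^Q$, where
\[
R(z)=n\bigl(L-\Theta(z/n)\bigr),\qquad W(z)=nw(z/n),\qquad Q=-K_0|W|^2/R,
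\]
and $K_0$ is a large constant. This factor is used as long as $R\ge n\alpha$, where
\[
\alpha=(n^{-1}\log n)^{1/3}.
\]

A \emph{chart} is a ball $\cB$ of centre $n\gamma(s)$ and radius $\delta_0n$, together with the blocks given by Proposition~\ref{prop:renewal} at $t_0=\bt(s)$. We take $\delta_0=\delta_0(s)$ so small that, on the ball of twice the radius, $\nabla\Phi$ and $\nabla\Theta$ stay well inside $U$ and have scalar product at least $c|\xi|$ with every $\xi\in\cY$. We may decrease $\delta_0$ further below. The \emph{reduced weight} of a block, or of a concatenation, going from $z$ to $z'$ is its weight times $e^{\Phi(z')-\Phi(z)}$. By Proposition~\ref{prop:renewal}(iii), the blocks of diameter at least $r$ that start at a given point of $\cB$ and end in $\cB$ have total reduced weight at most $Ce^{-cr}$.

Only finitely many charts will be used. We set
\[
\ell=K_1\log n,\qquad \epsilon_n=K_2n^{-1/3}\log n,
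\]
with $K_1$ large and then $K_2$ much larger. A block is \emph{short} if its diameter is at most $\ell$.

\subsection{One-step estimates}

Let $\cL f=f''+(\omega_1-Z)f$, so that $\cL\psi=0$. Fix a smooth function $g:\R\to[1,2]$ with $g(Z)=2-4Z^2$ for $|Z|\le\frac14$ and $g(Z)=1$ for $|Z|\ge1$. Let $I=[\frac14,6]$. Since $\psi>0$ on $I$,
\begin{equation}\label{eq:g}
\cL g\le-\tfrac12(1+Z)+C\psi\,\mathbf 1_{I}\qquad\text{on }[0,\infty).
\end{equation}
Our barriers are
\[
f_\pm=\psi\pm\epsilon_ng .
\]
On $[0,\infty)$ we have $\epsilon_n\le f_+\le1$. Moreover,
\begin{equation}\label{eq:support}
Z\ge0\ \text{ and }\ f_-(Z)>0\quad\Longrightarrow\quad c\epsilon_n\le Z\le C(\log n)^{2/3},
\end{equation}
where $c$ does not depend on $K_2$. For $z\in\Lambda_n\cap\cB$, put
\[
P^Qf(z)=\sum_{\text{short middle blocks}}\wt\cdot\,e^{(\Phi+Q)(z+\xi)-(\Phi+Q)(z)}f\bigl(Z(z+\xi)\bigr),
\]
and let $Pf$ be the same sum without $Q$. Below, $f$ alone stands for $f(Z(z))$.

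\begin{lemma}\label{lem:step}
Let $z\in\Lambda_n\cap\cB$.
\begin{enumerate}
\item[(a)] If $Z\notin I$, then $Pg\le g-cn^{-2/3}$.
\item[(b)] $Pf_+\le(1+Cn^{-1}\log n)f_+-n^{-1}$.
\item[(c)] Fix $K>0$. If $f_->0$, $R\ge n\alpha$ and $|W|\le K\alpha R$, then, for $n\ge n_0(K)$,
\[
P^Qf_-\ge\bigl(1-C/R-Cn^{-1}\log n\bigr)f_-,
\]
where $C$ does not depend on $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta=n^{-2/3}(1+Z)$, which is at most $C\delta_0$, and let $\theta=|W|/R$. For (a) and (b), read $Q=0$, $\theta=0$ and $R=n$. Put $t=\nabla(\Phi+Q)(z)$. Within distance $\ell$ of $z$,
\[
|\nabla^2(\Phi+Q)|\le C/R,\qquad|\nabla Z|\le Cn^{-1/3},\qquad|\nabla^2Z|\le Cn^{-4/3}.
\]
The functions $f\in\{g,f_+,f_-\}$ have three bounded derivatives on $[-1,\infty)$, and $R\ge n^{2/3}$. Taylor's formula and the exponential tails of the blocks thus give
\begin{equation}\label{eq:taylor}
P^Qf=M(t)f+\nabla M(t)\cdot\nabla Z\,f'+\tfrac12\nabla^2M(t)[\nabla Z,\nabla Z]f''+O\bigl(|f|/R+1/n\bigr).
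\end{equation}

We now evaluate the three coefficients. The quantities $\bt,\bv,\nu,\sigma,\lambda,\nabla w_i$ are taken at the projection of $z/n$ onto $\partial\Omega$. We have $\nabla\Phi=\bt+O(\eta)$ and $n^{1/3}\nabla Z=\lambda\nu+O(\eta)$. Since $\rho=n^{-2/3}Z/\lambda$ and $\kappa/(\sigma^2\lambda)=\sigma^2\lambda^2/2$, it follows from~\eqref{eq:eikonal} and the definition of $\Psi$ that
\[
H(\nabla\Phi)=1+\tfrac12\sigma^2\lambda^2n^{-2/3}(\omega_1-Z)+O(\eta^2).
\]
Next,
\[
\nabla Q=\zeta-K_0\theta^2\bt+O(\theta\eta),\qquad\text{where }\zeta=-2K_0\sum_i(W_i/R)\nabla w_i .
\]
By~\eqref{eq:geom}, $\bv\cdot\zeta=0$ and $\nabla^2H(\bt)[\zeta,\nu]=0$. The form $\nabla^2H(\bt)$ is positive definite on $\bv^\perp$, and the $\nabla w_i$ are independent, so $\nabla^2H(\bt)[\zeta,\zeta]\ge cK_0^2\theta^2$. For $K_0$ large,
\[
H(t)-H(\nabla\Phi)=-K_0\theta^2+\tfrac12\nabla^2H(\bt)[\zeta,\zeta]+O(\theta\eta+\theta^3)\ge\theta^2-C\theta\eta .
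\]
Also, both $H(t)-1$ and $\nabla H(t)\cdot\nu$ are $O(\eta+\theta^2)$. Let $D=\frac12m(\bt)\sigma^2\lambda^2$. From $M=1+m(H-1)$ and $\bv\cdot\nu=0$ we obtain
\begin{align*}
M(t)&\ge1+Dn^{-2/3}(\omega_1-Z)-C\eta^2,\\
\nabla M(t)\cdot\nabla Z&=O\bigl(n^{-1/3}(\eta+\theta^2)\bigr),\\
\tfrac12\nabla^2M(t)[\nabla Z,\nabla Z]&=n^{-2/3}\bigl(D+O(\eta+\theta)\bigr).
\end{align*}
In the first line, the terms of order $\theta\eta$ have been absorbed using the gain $\theta^2$. When $Q=0$, that line is an equality up to $O(\eta^2)$.

For our three functions, $(1+Z)(|f'|+|f''|)$ is bounded on $[0,\infty)$. So~\eqref{eq:taylor} yields
\begin{equation}\label{eq:P}
Pf=f+Dn^{-2/3}\cL f+O\bigl(\eta^2|f|+1/n\bigr),
\end{equation}
and, in the situation of (c),
\begin{equation}\label{eq:PQ}
P^Qf_-\ge f_-+Dn^{-2/3}\cL f_--Cf_-/R-C\bigl(\eta^2+1/n+n^{-1/3}\theta^2+n^{-2/3}\theta\bigr).
\end{equation}

If $Z\notin I$, then $Dn^{-2/3}\cL g\le-c\eta$ by~\eqref{eq:g}. This dominates the error in~\eqref{eq:P} when $\delta_0$ is small, which proves (a). For (b), \eqref{eq:g} gives
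\[
Dn^{-2/3}\cL f_+\le-c\epsilon_n\eta+C\epsilon_nn^{-2/3}f_+ .
\]
The first term dominates the error, because $\eta^2f_+\le Cn^{-4/3}+2\epsilon_n\eta^2$ and $\epsilon_n\eta\ge n^{-1}\log n$. For (c), \eqref{eq:g} and $\psi\le f_-+2\epsilon_n$ give
\[
Dn^{-2/3}\cL f_-\ge c\epsilon_n\eta-C\epsilon_nn^{-2/3}f_- .
\]
By~\eqref{eq:support} and $\theta\le K\alpha$, the last bracket in~\eqref{eq:PQ} is $O(n^{-1}(\log n)^{2/3})=o(\epsilon_n\eta)$.
\end{proof}

\subsection{Upper bounds in a chart}

Let $\sG(a,b)$ be the total reduced weight of the sequences of middle blocks from $a$ to $b$ whose junctions, including $a$ and $b$, all lie in $\Lambda_n\cap\cB$.

\begin{lemma}\label{lem:green}
For $a,b\in\Lambda_n\cap\cB$,
\[
\sG(a,b)\le n^C\qquad\text{and}\qquad\phi(a\lra b\text{ in }\Lambda_n\cap\cB)\le n^Ce^{\Phi(a)-\Phi(b)} .
\]
The sequences of $k$ blocks in which no junction has $Z\in I$ contribute at most $2e^{-ckn^{-2/3}}$ to $\sG(a,b)$.
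\end{lemma}
\begin{proof}
Let $\hat P$ be the one-step kernel of $\sG$. A short block starting in $\Lambda_n$ ends at a point where $Z\ge-C\ell n^{-1/3}$, and $f_+\ge0$ there because $K_2\gg K_1$. So the terms of $Pf_+$ that leave $\Lambda_n\cap\cB$ are non-negative. The blocks that are not short have total reduced weight at most $n^{-2}$. Hence Lemma~\ref{lem:step}(b) gives $\hat Pf_+\le(1+Cn^{-1}\log n)f_+$. A sequence has at most $Cn$ blocks, and $\epsilon_n\le f_+\le1$, so iterating gives the first bound. The last claim follows in the same way from Lemma~\ref{lem:step}(a).

Finally, if $a\lra b$ in $\Lambda_n\cap\cB$, then all the junctions of the string lie in that set. Summing over the end blocks and over the exceptional blocks gives the second bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:free}}

By compactness, if $\delta$ is small, then boundedly many level sets of $\Phi$ cut the tube $\cT$ into \emph{sections}, each of which lies in a chart, at distance of order $n$ from its complement. We include the chart centred at $ny$ in our finite family.

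\subsection{Lower bound}

\begin{lemma}\label{lem:LB}
$\phi_{\Lambda_n}(x_n\lra y_n)\ge n^{-C}e^{\Phi(x_n)-\Phi(y_n)}$.
\end{lemma}
\begin{proof}
Write $a\rightsquigarrow b$ if $\phi_{\Lambda_n}(a\lra b)\ge n^{-C}e^{\Phi(a)-\Phi(b)}$ for some constant $C$. By FKG, boundedly many such relations can be chained. By finite energy, $a\rightsquigarrow b$ if the two points are joined by a path of length $O(\log n)$ in $\Lambda_n$. Let
\[
F=e^Q\max(f_-(Z),0),\qquad \cG_j=\{z\in\cT:R\ge n\alpha,\ F\ge n^{-j}\}.
\]
On $\cG_j$, \eqref{eq:support} holds and $K_0|W|^2\le jR\log n$. So Lemma~\ref{lem:step}(c) applies there, and heights are at least $cK_2\log n$, a large multiple of $\ell$. Moving from $x_n$ for $C\log n$ steps in the lattice direction closest to $\nu(x)$, we reach $\cG_1$.

\medskip\noindent\textbf{We first cross one section.}
In the last section, we take $\{R=2n\alpha\}$ as the far end. We claim that for each $j$ there is $j'$ with the following property: for every $a\in\cG_j$ in the section, there is $b\in\cG_{j'}$, at distance at most $\ell$ beyond the far end, with $a\rightsquigarrow b$.

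Let $j'>j$. Concatenate short middle blocks from $a$, and stop at the first junction that is outside $\cG_{j'}$ or beyond the far end. These sequences stay within $o(n)$ of $n\gamma$, and hence in the chart. Let $\sG'(a,b)\le\sG(a,b)$ be the reduced weight of those that stop at $b$. Each block decreases $R$ by at least $c$. Along any sequence, the factors in Lemma~\ref{lem:step}(c) therefore have product at least $n^{-C_1}$, with $C_1$ independent of $j'$. Iterating that inequality gives
\[
n^{-j}\le F(a)\le n^{C_1}\sum_b\sG'(a,b)F(b).
\]
By Lemma~\ref{lem:green}, the points $b\notin\cG_{j'}$ contribute at most $n^{C_2-j'}$, with $C_2$ independent of $j'$. Take $j'=j+C_2+1$. Since $F\le1$, some $b\in\cG_{j'}$ beyond the far end has $\sG'(a,b)\ge n^{-C}$.

The sequences counted in $\sG'(a,b)$ lie in $\Lambda_n$, as their blocks are short and their junctions are high enough. This remains true after attaching a fixed left and a fixed right block. Proposition~\ref{prop:renewal}(ii), \eqref{eq:sandwich} and finite energy now give $a\rightsquigarrow b$.

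Applying the claim to each section in turn, we obtain $j$ and $b\in\cG_j$ such that $x_n\rightsquigarrow b$ and $R(b)\in[n\alpha,2n\alpha]$. Both $|W(b)|$ and $h(b)$ are $O(n\alpha^2)$. As $(\Theta,w,\rho)$ are smooth coordinates,
\[
b=ny-R(b)\dot\gamma(L)+O(n\alpha^2).
\]

\medskip\noindent\textbf{We now reach $y_n$.}
Let $b'$ be joined to $y_n$ by a path of length $O(\log n)$ and have height a large multiple of $\ell$. Let $o$ be a lattice point nearest to $\frac12(b+b')+C_3n\alpha^2\nu(y)$. The segments $[b,o]$ and $[o,b']$ have length of order $n\alpha$, direction within $O(\alpha)$ of $\dot\gamma(L)$, and height $O(n\alpha^2)$. For $C_3$ large, the height increases at rate at least $\alpha$ from $b$ to $o$, and also from $b'$ to $o$.

Along both segments, $\nabla\Phi=\bt(L)+O(\alpha)$ and $H(\nabla\Phi)=1+O(\alpha^2)$. For $\tau(\be)=1$, the smooth function $t\mapsto t\cdot\be$ on $\partial\bK$ has maximum $1$, attained at $\nabla\tau(\be)$. So $\nabla\Phi\cdot\be\ge1-C\alpha^2$ if $\be$ is the direction of the segment. Since $n\alpha^3=\log n$,
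\begin{equation}\label{eq:chord}
\tau(o-b)\le\Phi(o)-\Phi(b)+C\log n,
\end{equation}
and likewise for $[o,b']$.

Consider the bridge from $b$ to $o$. Let $S_0,\dots,S_k$ be its junctions, and let $\zeta_i=S_i-S_0-\frac ik(S_k-S_0)$. With probability at least $\frac12$, all its blocks are short and $\max_{i,i'}|\zeta_i-\zeta_{i'}|\le n^{0.4}$. This event and the law of the bridge are invariant under cyclic shifts of the middle blocks. One of the $k$ shifts makes $\nabla h(b)\cdot\zeta_i\ge0$ for all $i$. So all three conditions hold with probability at least $c/n$. Each vertex of the cluster is then of the form $z=z'+\zeta_i+O(\ell)$ with $z'\in[b,o]$. Using $|\nabla^2h|\le C/n$, we get
\[
h(z)\ge h(b)+\alpha|z'-b|-Cn^{-0.6}|z'-b|-C\ell>0 .
\]
The cluster thus lies in $\Lambda_n$, and~\eqref{eq:OZ}, \eqref{eq:sandwich} and~\eqref{eq:chord} give $b\rightsquigarrow o$. The same argument with $\nabla h(b')$ gives $o\rightsquigarrow b'$. Finally, $b'\rightsquigarrow y_n$.
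\end{proof}

\subsection{Upper bound}

\begin{lemma}\label{lem:UB}
For all $a,b\in\cT$,
\begin{equation}\label{eq:tube}
\phi(a\lra b\text{ in }\cT)\le n^Ce^{\Phi(a)-\Phi(b)} .
\end{equation}
Moreover, $\phi_{\Lambda_n}(x_n\lra y_n)\le n^Ce^{\Phi(x_n)-\Phi(y_n)}$.
\end{lemma}
\begin{proof}
We may assume that $\Phi(a)<\Phi(b)$. Cut the interval $[\Phi(a),\Phi(b)]$ at the levels that separate the sections. Shorten each resulting interval by $C\log n$ at both ends, and discard those that become empty. A path from $a$ to $b$ in $\cT$ crosses the part of $\cT$ corresponding to each remaining interval. By Lemma~\ref{lem:green} and a union bound over the endpoints, the crossing of an interval of length $l$ has probability at most $n^Ce^{-l}$. There are boundedly many crossings, and Lemma~\ref{lem:comp}(c) decouples them. This proves~\eqref{eq:tube}. The second claim follows from~\eqref{eq:sandwich}, \eqref{eq:total} and Lemma~\ref{lem:loc}.
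\end{proof}

\section{Proof of Theorem~\ref{thm:FS}}\label{sec:FS}

We use the chart centred at $z_*$, with its cone $\cY$. Fix $\delta_1$ small, then take the tube radius $\delta$ much smaller, and set
\[
\cS=\{z\in\cT:|\Phi(z)-\Phi(z_*)|\le\delta_1n\},\qquad \cB^\circ=\{z:|z-z_*|\le\delta n/2\},\qquad T=\log^4n .
\]
The slab $\cS$ lies in the chart, and its two ends lie in $\{\pm t_*\cdot(z-z_*)\ge\delta_1n/2\}$. We prove the theorem for the ball $\cB^\circ$.

By Lemmas~\ref{lem:LB} and~\ref{lem:loc}, with high probability $\cC_n$ lies within distance $o(n)$ of $n\gamma$. By Lemma~\ref{lem:LB}, we may also neglect any event of $\phi_{\Lambda_n}$-probability at most $e^{\Phi(x_n)-\Phi(y_n)-c\log^2n}$.

\subsection{Cutting out a window}

For a vertex $u$, let $\cC^-(u)$ consist of the vertices reached from $x_n$ by open paths avoiding $u$, together with all the open edges that touch them. Define $\cC^+(u)$ in the same way from $y_n$. The event $\{\cC^-(u)=\Gamma\}$ fixes the edges touching $V(\Gamma)\setminus\{u\}$. Since $\Gamma$ is attached to the rest only through $u$, the other edges then have the free measure on the graph from which these vertices are removed.

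Call $u$ \emph{pivotal} if it lies on every open path from $x_n$ to $y_n$. A pivotal vertex $u\in\cB^\circ$ with $Z(u)\in I$ is
\begin{itemize}
\item \emph{left-good} if $\fs(u)\in[-2T,-T]$ and $\fs\le\fs(u)$ on $\cC^-(u)\cap\cB^\circ$;
\item \emph{right-good} if $\fs(u)\in[T,2T]$ and $\fs\ge\fs(u)$ on $\cC^+(u)\cap\cB^\circ$.
\end{itemize}
Pivotal vertices are ordered from $x_n$ to $y_n$. Let $u$ be the first left-good one and $v$ the last right-good one. Note that $v\notin\cC^-(u)$, so $u$ precedes $v$.

\begin{lemma}\label{lem:window}
With probability tending to one, $u$ and $v$ exist and satisfy
\begin{equation}\label{eq:aligned}
|u-z_*|=o(n),\qquad \frac{v-u}{\tau(v-u)}=\dot\gamma(s_*)+o(1).
\end{equation}
Given $u$, $v$, $\cC^-(u)$ and $\cC^+(v)$, the rest of $\cC_n$ has the law of $\cC_u$ under $\phi_{\Lambda'}(\,\cdot\mid u\lra v)$. Here $\Lambda'$ is an induced subgraph of $\Lambda_n$ containing $u$, $v$ and all $z\in\Lambda_n\cap\cB^\circ$ with $\fs(u)<\fs(z)<\fs(v)$.
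\end{lemma}
\begin{proof}
The pivotal vertices preceding $u$, and whether they are left-good, can be read from $\cC^-(u)$. The same holds for $v$ and $\cC^+(v)$. The last statement thus follows from the Markov property described above.

\medskip\noindent\textbf{We show that $u$ and $v$ exist.}
Let $B$ depend on the edges of $\cS$. A path from $x_n$ to $y_n$ in $\cT$ crosses the two parts of $\cT$ at distance $C\log n$ from $\cS$. So Lemma~\ref{lem:comp}(c) and~\eqref{eq:tube} give
\[
\phi_{\Lambda_n}(\{x_n\lra y_n\text{ in }\cT\}\cap B)\le n^Ce^{\Phi(x_n)-\Phi(y_n)+2\delta_1n}\phi_{\Lambda_n}(B).
\]
We can therefore neglect $B$ if $\phi_{\Lambda_n}(B)\le e^{-2\delta_1n-c\log^2n}$. We check this for two events. An \emph{$\cS$-cluster} is a cluster of the configuration restricted to $\cS$, and it is \emph{crossing} if it meets both ends of $\cS$.

Let $B_1$ be the event that some crossing $\cS$-cluster has no cone point with $Z\in I$ and $\fs\in[-2T,-T]$, or none with $Z\in I$ and $\fs\in[T,2T]$. A cone point of a cluster, in either time range, is also a cone point of every crossing connected subgraph. So $B_1$ is increasing, and $\phi_{\Lambda_n}(B_1)\le\phi(B_1)$. For the same reason, $\phi(B_1)$ is at most the weight of the strings joining the two ends of $\cS$ whose junctions lie in $\cS$ and avoid $\{Z\in I\}$ in one of the two time ranges. By Lemma~\ref{lem:green}, the strings containing a block of diameter larger than $\log^2n$ have reduced weight at most $n^Ce^{-c\log^2n}$. The others contain at least $cTn^{2/3}/\log^2n$ consecutive middle blocks whose junctions avoid $\{Z\in I\}$. The last claim of Lemma~\ref{lem:green} gives the same bound for them.

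Let $B_2$ be the event that there are a crossing $\cS$-cluster and an open path, disjoint from it, that joins a vertex of $\cB^\circ$ to distance $\sqrt n$. Given the $\cS$-cluster of a vertex, the edges in a box around a point of $\cB^\circ$ that do not touch this cluster are dominated by the wired measure on the box. So~\eqref{eq:decay} and~\eqref{eq:tube} give $\phi_{\Lambda_n}(B_2)\le n^Ce^{-2\delta_1n-c\sqrt n}$.

Suppose that neither event occurs and that $\cC_n$ lies within $o(n)$ of $n\gamma$. Every path of $\cC_n$ that crosses $\cS$ visits $\cB^\circ$. Since $B_2$ fails, all these paths and all the vertices of $\cC_n\cap\cB^\circ$ belong to a single $\cS$-cluster $\Gamma$. Since $B_1$ fails, $\Gamma$ has a cone point $u'$ with $Z(u')\in I$ and $\fs(u')\in[-2T,-T]$, and necessarily $u'\in\cB^\circ$. Every crossing passes through $u'$, so $u'$ is pivotal. An open path from $x_n$ avoiding $u'$ cannot cross $\cS$. If it ends in $\cB^\circ$, its last stretch runs in $\Gamma$ from the near end of $\cS$, and hence stays in $u'-\cY$. So $u'$ is left-good. A right-good vertex exists by symmetry.

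\medskip\noindent\textbf{We prove~\eqref{eq:aligned}.}
By localization, $u$ and $v$ are within $o(n)$ of $z_*$. Fix two such vertices $a,b$ with $\fs(b)-\fs(a)\ge2T$. Conditioning on $\cC^-(a)$, then on $\cC^+(b)$, and using monotonicity, we get
\begin{align*}
\phi_{\Lambda_n}(a,b\text{ pivotal in this order},\ \cC_{x_n}\subset\cT)
&\le\phi(x_n\lra a\text{ in }\cT)\,\phi(a\lra b)\,\phi(b\lra y_n\text{ in }\cT)\\
&\le n^Ce^{\Phi(x_n)-\Phi(y_n)}e^{\Phi(b)-\Phi(a)-\tau(b-a)} .
\end{align*}
Here $\Phi(b)-\Phi(a)=t_*\cdot(b-a)+o(|b-a|)$. If the direction of $b-a$ differs from $\dot\gamma(s_*)$ by a fixed amount, then strict convexity makes the last factor at most $e^{-cn^{2/3}}$. A union bound concludes the proof.
\end{proof}

The vertices appearing in Theorem~\ref{thm:FS} all belong to the middle part of $\cC_n$. It is therefore enough to treat an arbitrary deterministic sequence $(u,v,\Lambda')$ with the properties listed in Lemma~\ref{lem:window} and with $Z(u),Z(v)\in I$, $\fs(u)\in[-2T,-T]$, $\fs(v)\in[T,2T]$. We fix such a sequence from now on.

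\subsection{Coupling with a Brownian bridge}

Put
\[
N=\tau(v-u),\qquad \be=(v-u)/N,\qquad t=\nabla\tau(\be),\qquad T'=Nn^{-2/3}\asymp T,
\]
and
\[
\kappa_n=\nabla^2\rho(u/n)[\be,\be],\qquad \sigma_n^2=\Var_{\mathsf p_t}\bigl(\nabla h(u)\cdot\xi\bigr)/m(t).
\]
By~\eqref{eq:aligned} and Proposition~\ref{prop:renewal}(iv), $\kappa_n\to\kappa(s_*)$ and $\sigma_n\to\sigma(s_*)$. The numbers $h_0=n^{-1/3}h(u)$ and $h_1=n^{-1/3}h(v)$ stay in a compact subset of $(0,\infty)$. Let $Y$ be a Brownian bridge from $h_0$ to $h_1$ on $[0,T']$, with variance $\sigma_n^2$ per unit time, and set
\[
X(s)=Y(s)-\tfrac12\kappa_ns(T'-s),\qquad \Pi(r)=P(\min X>r),\qquad \eta_n=n^{-1/10}.
\]
The next lemma is the classical computation behind~\cite{FS05}.

\begin{lemma}\label{lem:BM}
We have $\Pi(0)\ge e^{-CT^3}$ and $\Pi(-\eta_n)/\Pi(2\eta_n)\to1$. If $s_n\to\infty$ and $T'-s_n\to\infty$, then $X(s_n+\cdot)$ conditioned on $\min X>0$ converges in law to $\cX$, uniformly on compact sets.
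\end{lemma}
\begin{proof}
Let $\cK_s$ be the Dirichlet heat kernel of $\frac12\sigma_n^2\partial_r^2-\kappa_n\sigma_n^{-2}r$ on $(0,\infty)$, and let $\cK^0_s$ be the Gaussian kernel of $\frac12\sigma_n^2\partial_r^2$ on $\R$. By the Cameron--Martin formula, the law of $X$ has a density proportional to $\exp(-\kappa_n\sigma_n^{-2}\int X)$ with respect to that of $Y$, and
\[
\Pi(r)=\exp\Bigl(\frac{\kappa_nT'(h_0+h_1-2r)}{2\sigma_n^2}-\frac{\kappa_n^2T'^3}{24\sigma_n^2}\Bigr)\frac{\cK_{T'}(h_0-r,h_1-r)}{\cK^0_{T'}(h_0,h_1)} .
\]
Up to scaling, the operator does not depend on $n$. Its spectrum is discrete, and its normalized ground state $\psi_n$ is proportional to $\psi((2\kappa_n/\sigma_n^4)^{1/3}\,\cdot\,)$. If $-E_n$ is the top eigenvalue, then $e^{E_ns}\cK_s(r,r')-\psi_n(r)\psi_n(r')\to0$ as $s\to\infty$, uniformly in $n$ and on compact sets. As $T'\eta_n\to0$, the first two claims follow.

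For the third, the conditioned process at times $s_n\pm s$ has joint density
\[
\cK_{s_n-s}(h_0,r)\,\cK_{2s}(r,r')\,\cK_{T'-s_n-s}(r',h_1)\big/\cK_{T'}(h_0,h_1).
\]
This converges pointwise to the density of $(\cX(-s),\cX(s))$. Between these times, both processes are area-tilted positive bridges, with converging parameters. Scheff\'e's lemma gives the claim.
\end{proof}

Fix $\varepsilon>0$ small, depending only on $d$. Consider the bridge between two points at bounded distance from $u$ and $v$. Its \emph{ends} $\cE$ consist of the two end blocks, the first and last $\lceil n^\varepsilon\rceil$ middle blocks, and the number $k$ of remaining, \emph{inner}, blocks. Given $\cE$, the inner blocks are i.i.d.\ with law $\mathsf p_t$, conditioned on their total displacement. Call $\cE$ \emph{typical} if its blocks have diameter at most $n^\varepsilon$ and this conditioning event has probability at least $e^{-n^\varepsilon}$. Strings that are exceptional or have too few blocks count as atypical. The total tilted weight is at least $n^{-C}$, so the ends are typical with probability at least $1-e^{-cn^\varepsilon}$.

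\begin{lemma}\label{lem:coupling}
Given any typical $\cE$, the bridge can be coupled with $X$ so that the following holds with probability at least $1-e^{-n^\varepsilon}$. For each vertex $z$ of the cluster, there is $s\in[0,T']$ such that
\begin{equation}\label{eq:close}
|z-u-sn^{2/3}\be|\le n^{0.4},\qquad|n^{-1/3}h(z)-X(s)|\le\eta_n .
\end{equation}
Conversely, for each $s\in[0,T']$ there is a junction $z$ satisfying~\eqref{eq:close}.
\end{lemma}
\begin{proof}
The conditioned law has density at most $e^{n^\varepsilon}$ with respect to the i.i.d.\ law. We may thus discard events of i.i.d.\ probability at most $n^Ce^{-cn^{2\varepsilon}}$, and we do so without further mention. Since $\mathsf p_t$ has mean displacement $m(t)\be$, typicality forces $k=N/m(t)+O(n^{1/3+2\varepsilon})$.

Let $\xi_1,\dots,\xi_k$ be the inner displacements and let $\xi'_1,\dots,\xi'_k$ be an unconditioned sample. All blocks have diameter at most $n^{2\varepsilon}$. By Hoeffding's inequality~\cite{Hoe63}, each of the $O(n^{2d\varepsilon})$ possible values occurs in the two lists the same number of times, up to $O(n^{1/3+2\varepsilon})$. Both lists are exchangeable, so we may couple them as follows. Sample the two multisets, pair equal values as far as possible, pair the others arbitrarily, and put the $k$ pairs in uniform random order. At most $n^{1/3+C\varepsilon}$ pairs are unequal, and they are of at most $n^{C\varepsilon}$ types. The number of pairs of a given unequal type among the first $i$ is hypergeometric. By~\cite{Hoe63} again, it is within $n^{1/6+C\varepsilon}$ of its mean. Therefore, if
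\[
\zeta_i=\sum_{l\le i}\xi_l-\frac ik\sum_{l\le k}\xi_l
\]
and $\zeta_i'$ is defined in the same way, then $\max_i|\zeta_i-\zeta_i'|\le n^{1/6+C\varepsilon}$. We also have $\max_i|\zeta_i|\le n^{1/3+2\varepsilon}$.

We now use the Koml\'os--Major--Tusn\'ady theorem in the uniform form due to Sakhanenko~\cite{Sak84}. It states that a centred i.i.d.\ walk of $k$ steps can be coupled with a Brownian motion of the same variance, so that their maximal distance exceeds $r$ with probability at most $Cke^{-cr}$. The constants depend only on a lower bound for the variance and an upper bound for an exponential moment. Applied to $\nabla h(u)\cdot\xi'_l$, and combined with the estimate on $k$, it gives a standard Brownian bridge $Y_0$ on $[0,1]$ with
\[
\nabla h(u)\cdot\zeta_i=\sigma_n\sqrt N\,Y_0(i/k)+O(n^{1/5}).
\]
We build $Y$, and hence $X$, from $Y_0$ by scaling.

The $i$-th inner junction is $u+\frac ikN\be+\zeta_i+O(n^{2\varepsilon})$. Since $|\nabla^2h|\le C/n$ and $|\nabla^3h|\le C/n^2$, Taylor's formula gives, for $s\in[0,T']$ and $|\zeta|\le n^{0.4}$,
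\[
h(u+sn^{2/3}\be+\zeta)=n^{1/3}\Bigl(h_0+\frac s{T'}(h_1-h_0)-\frac{\kappa_n}2s(T'-s)\Bigr)+\nabla h(u)\cdot\zeta+O(n^{0.1}).
\]
So~\eqref{eq:close} holds for this junction and $s=iT'/k$, with $O(n^{-2/15})$ in place of $\eta_n$. Every vertex is within $O(n^{2\varepsilon})$ of an inner junction, and $X$ oscillates by at most $n^{-1/5}$ over time intervals of length $T'/k$. Both claims follow.
\end{proof}

\subsection{Removing the boundary interaction}

\begin{lemma}\label{lem:local}
The conclusion of Theorem~\ref{thm:FS} holds for $\cC_u$ under $\phi_{\Lambda'}(\,\cdot\mid u\lra v)$.
\end{lemma}
\begin{proof}
Let $\bQ$ be the joint law of the bridge from $u$ to $v$ and of $X$, coupled as in Lemma~\ref{lem:coupling} (and independent if $\cE$ is atypical). Under $\bQ$, the process $X$ is independent of $\cE$. For $\Gamma\ni u,v$, put
\[
\mu(\Gamma)=\phi_{\Lambda'}(\cC_u=\Gamma)/\phi(u\lra v).
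\]
By Lemma~\ref{lem:BM}, any quantity of order $e^{-n^c}$ is $o(\Pi(0))$.

\medskip\noindent\textbf{We first show that $\mu$ has total mass at least $c\,\Pi(0)$.}
Let $\mathbf i$ be a unit lattice vector with $t_*\cdot\mathbf i>0$. Let $u'=u+r_0\mathbf i$ and $v'=v-r_0\mathbf i$, where $r_0$ is a large constant. By~\eqref{eq:endtail}, with probability at least $\frac12$ the bridge from $u'$ to $v'$ has typical ends and lies in $\{\fs(u)<\fs<\fs(v)\}$. This event depends only on the ends. If in addition $\min X>2\eta_n$ and the coupling succeeds, then the cluster lies in $\Lambda'$. So~\eqref{eq:sandwich} gives $\phi_{\Lambda'}(u'\lra v')\ge c\,\Pi(0)\phi(u'\lra v')$. The claim follows by FKG and finite energy.

\medskip\noindent\textbf{We next discard the clusters that approach the boundary.}
Let $r=n^{\varepsilon/(2d)}$, and let $V$ be the union of the two balls of radius $r$ around $u$ and $v$. Call a vertex $z$
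\begin{itemize}
\item \emph{low} if $h(z)<\eta_nn^{1/3}$;
\item \emph{stray} if $|z-u|>n^{0.9}$, or if $z\notin V$ and $t_*\cdot z\notin[t_*\cdot u+\sqrt r,\ t_*\cdot v-\sqrt r]$.
\end{itemize}
A cluster is \emph{regular} if it has no low and no stray vertex. The event that $u\lra v$ in $\Lambda'$ through an irregular cluster is increasing, so we may bound its probability using $\phi$. On this event, all junctions lie in $\Lambda_n$. By cone confinement, a stray vertex requires an end block of diameter at least $\sqrt r$. If the coupling succeeds, junctions in $\Lambda_n$ force $\min X\ge-\eta_n$, and a low vertex forces $\min X<2\eta_n$. Hence
\[
\mu(\text{irregular})\le\Pi(-\eta_n)-\Pi(2\eta_n)+Ce^{-c\sqrt r}=o(\Pi(0)).
\]

\medskip\noindent\textbf{We finally compare the weights of regular clusters.}
Let $\Gamma$ be regular, and let $E_0$ be the set of edges touching the vertices of $\Gamma$ in $V$. Set $J=0$ if one of these vertices is not in $\Lambda'$, and
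\[
J=\phi_{\Lambda'}(E_0\cl)/\phi(E_0\cl)\le e^{Cr^d}=e^{Cn^{\varepsilon/2}}
\]
otherwise. The other edges of $\bar\Gamma$ are at distance at least $c\sqrt r$ from the complement of $\Lambda'$. We apply Lemma~\ref{lem:comp}(a), and then Lemma~\ref{lem:comp}(b) to the graphs $\Lambda'$ and $\Z^d$ with $E_0$ removed. This gives, uniformly over regular $\Gamma$,
\[
\mu(\Gamma)=(1+o(1))\,J\,\bQ(\cC_u=\Gamma).
\]
If $\cE$ is typical, then no inner block meets $V$ or contains a stray vertex, because $n^\varepsilon\gg r$. Thus
\[
J'=J\,\mathbf 1\{\cE\text{ typical, no stray vertex}\}
\]
is a function of $\cE$. Since $J\le e^{Cn^{\varepsilon/2}}$, atypical ends and failures of the coupling carry a mass $o(\Pi(0))$, even after weighting by $J$. When the coupling succeeds,
\[
\{\min X>2\eta_n\}\subset\{\text{no low vertex}\}\subset\{\min X\ge0\}.
\]
Consider the measure $\tilde\mu=J'\,\mathbf 1\{\min X>0\}\,\bQ$. By the independence of $X$ and $\cE$, and because $\Pi(2\eta_n)\sim\Pi(0)$, the total variation distance between $\mu$ and the cluster marginal of $\tilde\mu$ is $o(|\tilde\mu|)+o(\Pi(0))$, where $|\tilde\mu|$ is the total mass. By the first step, the two normalized laws are at total variation distance $o(1)$.

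Under $\tilde\mu/|\tilde\mu|$, the process $X$ has exactly its law conditioned on $\min X>0$, and~\eqref{eq:close} holds with probability tending to one. Let $s_n=-\fs(u)/(t_*\cdot\be)$. Both $s_n$ and $T'-s_n$ are of order $T$. If $z$ and $s$ satisfy~\eqref{eq:close}, then $\fs(z)=(s-s_n)\,t_*\cdot\be+o(1)$, and $t_*\cdot\be\to1$. Lemma~\ref{lem:BM} and Skorokhod's representation theorem complete the proof.
\end{proof}

\appendix
\section{The renewal representation}\label{app}

We prove Proposition~\ref{prop:renewal}. The device of expanding the dependence between pieces into random memory lengths comes from~\cite{OV18,AOV24}.

Let $\cY=\{z:t_0\cdot z\ge c_1\tau(z)\}$. A cone point of a triple $(\Gamma,a,b)$ is a vertex $u\ne a,b$ of $\Gamma$ such that $a\in u-\cY$, $b\in u+\cY$ and $\Gamma\subset(u-\cY)\cup(u+\cY)$. The decomposition of~\cite[Section~1.2, (1.3)--(1.8)]{CIV08}, which holds under~\eqref{eq:decay}, provides $c_1\in(0,1)$ such that
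\begin{equation}\label{eq:gap}
\phi\bigl(0\lra\xi,\ (\cC_0,0,\xi)\text{ has no cone point}\bigr)\le Ce^{-t_0\cdot\xi-c|\xi|}\qquad(\xi\in\Z^d).
\end{equation}

\medskip\noindent\textbf{Construction of the blocks.}
The cone points $u_1,\dots,u_k$ cut $\Gamma$ into pieces $\Gamma_0,\dots,\Gamma_k$, where $\Gamma_i$ starts at $u_i$ for $i\ge1$. For $0\le j\le i$, let
\[
\pi_{i,j}=\phi\bigl(\bar\Gamma_i\cl\bigm|\bar\Gamma_{i-1},\dots,\bar\Gamma_{i-j}\cl\bigr),
\]
and let $\pi_{i,-1}=0$. By Lemma~\ref{lem:comp}(a), $\phi(\cC_a=\Gamma)=\prod_i\varpi(\Gamma_i)\pi_{i,i}$. A point $z\in\Gamma_i$ is at distance at least $c(j+|z-u_i|)$ from $\Gamma_0\cup\dots\cup\Gamma_{i-j-1}$. So Lemma~\ref{lem:comp}(b) shows that $\pi_{i,j}$ is non-decreasing in $j$ and that
\begin{equation}\label{eq:memory}
\pi_{i,j}/\pi_{i,i}\ge F(j):=\exp(-Ce^{-cj}).
\end{equation}

Give each piece a label $j_i\in\{0,\dots,i\}$, and give the labelled triple the weight
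\[
\prod_i\varpi(\Gamma_i)\,(\pi_{i,j_i}-\pi_{i,j_i-1})\ge0 .
\]
These weights sum to $\phi(\cC_a=\Gamma)$. Declare $u_i$ to be a junction if $j_l\le l-i$ for all $l\ge i$. No factor of the weight involves pieces on both sides of a junction, so the weight factorizes there.

The exceptional blocks are the labelled triples of positive weight without a junction. The left, right and middle blocks are those among them that satisfy the corresponding confinement in (i). Since $\cY$ is convex, the cone points of a string are the cone points of its blocks and its concatenation points, and its junctions are exactly the latter. Cutting at the junctions is thus a weight-preserving bijection between labelled triples of positive weight and strings. This proves (i) and (ii).

\medskip\noindent\textbf{Exponential tails.}
By~\eqref{eq:memory} with $j=0$, the probability of $\Gamma$ is at most $C^k$ times the product of the probabilities of its pieces. By~\eqref{eq:gap}, the clusters from $0$ to $\xi$ with exactly $k$ cone points therefore have total probability at most $C^{k+1}e^{-t_0\cdot\xi-c|\xi|/2}$. For $c_2$ small, the sum over $k\le c_2|\xi|$ is at most $Ce^{-t_0\cdot\xi-c|\xi|/4}$.

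Given $\Gamma$, the normalized weights make the labels independent. By~\eqref{eq:memory}, they are dominated by an infinite i.i.d.\ sequence with distribution function $F$, and increasing the labels can only remove junctions. For that sequence, examine the index $i=1$. With probability $\prod_jF(j)>0$, it is a junction. Otherwise, the first $l\ge i$ with $j_l>l-i$ occurs after a delay with exponential tails, and we start afresh at the index $l+1$. The index of the first junction thus has exponential tails. So a triple with $k>c_2|\xi|$ cone points has no junction with conditional probability at most $Ce^{-c|\xi|}$. Since $\phi(0\lra\xi)\le e^{-t_0\cdot\xi}$, the blocks with displacement $\xi$ have total weight at most $Ce^{-t_0\cdot\xi-c|\xi|}$.

By~\eqref{eq:decay}, the blocks with displacement $\xi$ and diameter at least $r$ also have total weight at most $Ce^{-cr}$. A geometric mean of the two bounds, with a small exponent on the second, gives (iii).

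\medskip\noindent\textbf{The generating function.}
By~\eqref{eq:OZ} and (iii), the left, middle and right families are non-empty. By (ii) and (iii), for $t\in U$ the series $\sum_z\phi(0\lra z)e^{t\cdot z}$ converges if and only if $M(t)<1$. By~\eqref{eq:OZ}, it converges when $H(t)<1$ and diverges when $H(t)>1$. So $M=1$ on $U\cap\partial\bK$, by continuity. Finally, $\nabla M\cdot t_0>0$ by (i). The smooth functions $M-1$ and $H-1$ thus vanish to first order on the same hypersurface and have the same sign, which gives (iv) after shrinking $U$. \qed

\begin{thebibliography}{99}\small

\bibitem{Ale98} K.~S. Alexander. On weak mixing in lattice models. \emph{Probab. Theory Related Fields} 110, 1998.

\bibitem{AOV24} Y.~Aoun, S.~Ott and Y.~Velenik. Ornstein--Zernike behavior for Ising models with infinite-range interactions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60, 2024.

\bibitem{BCS00} D.~Bao, S.-S. Chern and Z.~Shen. \emph{An Introduction to Riemann--Finsler Geometry}. Springer, 2000.

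\bibitem{BD12} V.~Beffara and H.~Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. \emph{Probab. Theory Related Fields} 153, 2012.

\bibitem{CIV03} M.~Campanino, D.~Ioffe and Y.~Velenik. Ornstein--Zernike theory for finite range Ising models above $T_c$. \emph{Probab. Theory Related Fields} 125, 2003.

\bibitem{CIV08} M.~Campanino, D.~Ioffe and Y.~Velenik. Fluctuation theory of connectivities for subcritical random cluster models. \emph{Ann. Probab.} 36, 2008.

\bibitem{CL26} J.~Chen and E.~Lubetzky. The limit shape and emergence of the Discrete Gaussian level lines. arXiv:2606.06612, 2026.

\bibitem{DRT19} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 2019.

\bibitem{FS05} P.~L. Ferrari and H.~Spohn. Constrained Brownian motion: fluctuations away from circular and parabolic barriers. \emph{Ann. Probab.} 33, 2005.

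\bibitem{Gri06} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{Hoe63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58, 1963.

\bibitem{Hsu89} P.~Hsu. Short-time asymptotics of the heat kernel on a concave boundary. \emph{SIAM J. Math. Anal.} 20, 1989.

\bibitem{IK88} N.~Ikeda and S.~Kusuoka. Short time asymptotics for fundamental solutions of diffusion equations. In \emph{Stochastic Analysis}, Lecture Notes in Math. 1322, Springer, 1988.

\bibitem{IOSV22} D.~Ioffe, S.~Ott, S.~Shlosman and Y.~Velenik. Critical prewetting in the 2d Ising model. \emph{Ann. Probab.} 50, 2022.

\bibitem{IOVW20} D.~Ioffe, S.~Ott, Y.~Velenik and V.~Wachtel. Invariance principle for a Potts interface along a wall. \emph{J. Stat. Phys.} 180, 2020.

\bibitem{ISV15} D.~Ioffe, S.~Shlosman and Y.~Velenik. An invariance principle to Ferrari--Spohn diffusions. \emph{Comm. Math. Phys.} 336, 2015.

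\bibitem{LK59} B.~R. Levy and J.~B. Keller. Diffraction by a smooth object. \emph{Comm. Pure Appl. Math.} 12, 1959.

\bibitem{LBL67} R.~M. Lewis, N.~Bleistein and D.~Ludwig. Uniform asymptotic theory of creeping waves. \emph{Comm. Pure Appl. Math.} 20, 1967.

\bibitem{NPSVV19} S.~Nechaev, K.~Polovnikov, S.~Shlosman, A.~Valov and A.~Vladimirov. Anomalous one-dimensional fluctuations of a simple two-dimensional random walk in a large-deviation regime. \emph{Phys. Rev. E} 99, 2019.

\bibitem{OV18} S.~Ott and Y.~Velenik. Potts models with a defect line. \emph{Comm. Math. Phys.} 362, 2018.

\bibitem{OV25} S.~Ott and Y.~Velenik. Random walk conditioned to stay above a non-flat floor: curvature effects. arXiv:2511.09280, 2025.

\bibitem{PV99} C.-E. Pfister and Y.~Velenik. Interface, surface tension and reentrant pinning transition in the 2D Ising model. \emph{Comm. Math. Phys.} 204, 1999.

\bibitem{Sak84} A.~I. Sakhanenko. Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed. \emph{Trudy Inst. Mat. (Novosibirsk)} 3, 1984.

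\end{thebibliography}

\end{document}
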